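\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\psl}{PSL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{\bfseries Rigidity of geodesic planes in 3-manifolds with a deep convex core}
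\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
McMullen, Mohammadi and Oh proved that in a convex cocompact, acylindrical hyperbolic 3-manifold, every geodesic plane is closed or dense in the interior of the convex core. They also showed that this analogue of Ratner's theorem can fail for quasifuchsian manifolds.

We prove that the dichotomy holds in every convex cocompact manifold whose convex core is sufficiently deep, whatever its topology. It holds for all quasifuchsian manifolds whose two conformal boundaries are far apart in the curve complex. It holds on a nonempty open subset of the deformation space of every nonelementary convex cocompact group, including the Schottky groups.

We also give a negative answer to a question of McMullen, Mohammadi and Oh: a plane in a quasifuchsian manifold can be neither closed nor dense even when its boundary circle contains uncountably many limit points.
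\end{abstract}

\section{Introduction}
This paper concerns the extent to which Ratner's theorem on geodesic planes survives in hyperbolic 3-manifolds of infinite volume.

\paragraph{Geodesic planes and the convex core.}
Let $\Gamma\subset G=\psl(2,\mathbb C)$ be a torsion-free, nonelementary Kleinian group with limit set $\Lambda$, and let $M=\Gamma\backslash\HH^3$. Write $M^*$ for the interior of the convex core $\core(M)=\Gamma\backslash\hull(\Lambda)$. If the Kleinian manifold $\Gamma\backslash(\HH^3\cup(S^2-\Lambda))$ is homeomorphic to a compact manifold $N$, we call $M$ a \emph{convex cocompact structure on $N$}. We always assume $\partial N\neq\emptyset$.

A circle $C\subset S^2$ bounds a plane in $\HH^3$, whose image $P\subset M$ is a \emph{geodesic plane}. We put $P^*=P\cap M^*$, and write $\pi_1(P)$ for the stabilizer in $\Gamma$ of the oriented circle $C$. If $M^*\ne\emptyset$, then $P$ meets $M^*$ exactly when $C$ \emph{separates} $\Lambda$, that is, has limit points on both sides. Let $\cC^*$ be the space of oriented circles separating $\Lambda$.

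\paragraph{The acylindrical case.}
In finite volume, every plane is closed or dense, by Ratner \cite{Rat} and Shah \cite{Sha}. Let us say that a convex cocompact $M$ has the \emph{Ratner property} if $M^*\neq\emptyset$ and
\begin{enumerate}[label=(\roman*),topsep=3pt,itemsep=0pt]
\item for every plane $P$ meeting $M^*$, either $P$ is dense in $M$, or $P^*$ is closed in $M^*$ and $\pi_1(P)$ is nonelementary;
\item every $\Gamma$-invariant subset of $\cC^*$ is closed or dense in $\cC^*$.
\end{enumerate}
By (i), all but countably many of the planes meeting $M^*$ are then dense.

\begin{thm}[\cite{MMO2}]\label{thm: mmo}
Convex cocompact acylindrical manifolds have the Ratner property.
\end{thm}

Zhang's exotic plane \cite{Zha} shows that one cannot ask for $P$ to be closed in $M$ in (i). The hypothesis cannot simply be dropped either, since some quasifuchsian manifolds contain planes with fractal closures \cite[Appx.~A]{MMO1}. For this reason the acylindrical setting is regarded in \cite{MMO2} as nearly optimal. To our knowledge, the Ratner property was not known for any manifold with an essential cylinder or a compressing disk.

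\paragraph{Beyond the acylindrical case.}
Our main results show that neither cylinders nor disks rule out rigidity. Let $S$ be a closed surface of genus $g\geq2$, and let $Q(X,Y)$ be the quasifuchsian structure on $S\times[0,1]$ with conformal boundaries $X$ and $Y$. Let $d_S(X,Y)$ be the least distance, in the curve complex of $S$, between a shortest geodesic of $X$ and a shortest geodesic of $Y$.

\begin{thm}\label{thm: qf}
There is a constant $L(g)$ such that $Q(X,Y)$ has the Ratner property whenever $d_S(X,Y)\geq L(g)$.
\end{thm}

\begin{thm}\label{thm: all}
If $N$ admits a convex cocompact structure, then a nonempty open set of its convex cocompact structures have the Ratner property. In fact, if an algebraic limit $M_\infty$ of such structures is tame, has no cusps and has limit set $S^2$, then every convex cocompact structure on $N$ close enough to $M_\infty$ has the Ratner property.
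\end{thm}

Taking $N$ to be a handlebody gives Schottky groups with the Ratner property, although their limit sets are Cantor sets.

\begin{cor}\label{cor: generic}
For almost every $Q(X,Y)$ with $d_S(X,Y)\ge L(g)$, and for a set of Schottky manifolds of positive measure in each genus $g\ge2$, every plane meeting $M^*$ is dense in $M$.
\end{cor}

\paragraph{Deep convex cores.}
Both theorems come from one geometric criterion. A point or a path is \emph{$\delta$-thick} if the injectivity radius there is at least $\delta$. Fix $\epsilon>0$ so small that the Margulis lemma applies to the $2\epsilon$-thin part. The \emph{electric length} of a path is the length of its $\epsilon$-thick portion, and $d_\epsilon$ denotes the resulting pseudometric. We say $M$ is \emph{$R$-deep} if there is a compact, path connected set $K\subset M^*$ such that $\pi_1(K)\to\pi_1(M)$ is onto and
$$d_\epsilon(K,\partial\core(M))\geq R.$$

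\begin{thm}\label{thm: main}
There is a constant $R=R(N,\epsilon)$ such that every $R$-deep convex cocompact structure on $N$ has the Ratner property.
\end{thm}

No lower bound on the injectivity radius is assumed. The constant comes from a compactness argument and is not effective.

\paragraph{Wild planes with many limit points.}
The wild quasifuchsian planes described in \cite[\S1]{MMO2} satisfy $|C\cap\Lambda|=2$. The question is raised there whether, in a quasifuchsian manifold, $|C\cap\Lambda|>2$ forces $P^*$ to be closed or dense. It does not.

\begin{thm}\label{thm: wild}
For every $m\geq2$ there are a quasifuchsian manifold $M$ and a circle $C$ with $|C\cap\Lambda|=2m$ such that $P^*$ is neither closed nor dense in $M^*$. There are also such examples with $C\cap\Lambda$ uncountable.
\end{thm}

\paragraph{Outline of the proof.}
The difficulty in infinite volume is to make horocycles recur. In \cite{MMO2} recurrence comes from the fact that $\Lambda$ is a Sierpi\'nski curve. We obtain it instead by showing that every half plane passing near $K$ meets the unit neighborhood of $K$ (Theorem~\ref{thm: half}).

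If this failed in deeper and deeper cores, we would get a geometric limit with a family of planes that are limits of half planes avoiding a connected invariant set. The thick part of the limit grows polynomially, whereas a plane grows exponentially, so these planes come back close to themselves. Unipotent dynamics then produces three of them through one point. Before the limit, the corresponding half planes enclose an octant of $\HH^3$. This disconnects the set they were supposed to avoid.

\paragraph{Questions.}
We do not obtain a characterization of the manifolds with the Ratner property. Two more specific problems remain open.
\begin{enumerate}[topsep=3pt,itemsep=3pt]
\item Can $L(g)$ be chosen independently of $g$?
\item Does a Schottky manifold have the Ratner property as soon as its conformal boundary is far from the disk set in the curve complex?
\end{enumerate}

\paragraph{Notes and references.}
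The use of minimal sets and polynomial divergence in Section~\ref{sec: dynamics} goes back to Margulis \cite{Mar} and Shah \cite{Sha}. We follow the version with thick sets from \cite{MMO1,MMO2}, arranged so that the Kleinian group may vary. Polynomial growth of the thick part was conjectured by McMullen, and proved with an explicit exponent by Brock, Canary and Minsky \cite{BCM} when the boundary is incompressible. We need a uniform version for arbitrary $N$, which we derive from sweepouts (compare \cite{Can,Bow2}) and a lemma of Parsons on searching trees \cite{Par}. The examples in Theorem~\ref{thm: wild} combine the orthogonal planes of \cite[Appx.~A]{MMO1} with reflection groups like those in \cite[\S2]{Zha}. For planes in acylindrical manifolds with cusps see \cite{BO}, and for planes in degenerate manifolds see \cite{Mj}.

Section~\ref{sec: growth} contains the growth estimate and Section~\ref{sec: dynamics} the dynamics. They are combined in Section~\ref{sec: half} to prove the theorem on half planes. The rigidity theorems are deduced in Section~\ref{sec: proofs}. Theorem~\ref{thm: wild} is proved in Section~\ref{sec: examples}, which can be read on its own.

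\section{Growth of the thick part}\label{sec: growth}
In this section, we prove the following estimate.

\begin{prop}\label{prop: growth}
For $0<\delta\le1$ there is a constant $d=d(N,\delta)$ with the following property. Let $M$ be a convex cocompact structure on $N$, let $r\geq2$, and suppose $B(x,3r+d)\subset\core(M)$. Then a $\delta$-separated set of points, each joined to $x$ by a $\delta$-thick path of length at most $r$, has at most $r^d$ elements.
\end{prop}

We first sweep out the core by surfaces of bounded area.

\begin{lm}\label{lm: sweep}
There is a constant $b=b(N)$ with the following property. Let $M'$ be the set of points of $M^*$ at distance more than $b$ from $\partial\core(M)$. Then there are measurable sets $\emptyset=A_0,A_1,\dots,A_m=M'$, each of perimeter at most $b$ in $M'$, with $\operatorname{vol}(A_i\triangle A_{i+1})\leq b$.
\end{lm}
\begin{proof}
We may assume $M^*\ne\emptyset$, so $\core(M)\cong N$. ``Bounded'' will mean bounded in terms of $N$. We use singular chains mod $2$, and regard a triangulation as a chain by way of its barycentric subdivision. A fixed triangulation of $N$ gives a 3-chain $c_1$ in $\core(M)$.

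Each component $\Sigma$ of $\partial\core(M)$ is a closed hyperbolic surface in its path metric \cite{EM}. By the thick--thin decomposition, $\Sigma$ has a triangulation whose triangles are \emph{small}, meaning that their lifts have bounded diameter. We can arrange that all but boundedly many triangles lie in boundedly many annuli, each of which is a stack of cylinders triangulated in one fixed pattern. Merge the first two cylinders of a stack into one, and repeat until every stack is a single cylinder. At every stage, only boundedly many triangles fail to be small.

The final triangulation has boundedly many triangles, so up to homeomorphism it belongs to a finite list. The mapping class group of $\Sigma$ is finitely generated. Hence we can pass from this triangulation to the one induced by $c_1$ in steps, each of which is an isotopy or, up to homeomorphism, one of finitely many changes of triangulation.

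Each step above changes the fundamental cycle of $\Sigma$ by the boundary of a 3-chain in $\Sigma$ with boundedly many simplices. For an isotopy this is the prism construction. Otherwise there are finitely many cases up to homeomorphism, and in each the difference is null-homologous in the relevant annulus or in $\Sigma$.

Running the steps backwards, one component at a time, we get 3-chains $c_0=0,c_1,\dots,c_m$. Each $c_{i+1}-c_i$ has boundedly many simplices, and lies in $\partial\core(M)$ if $i\geq1$. Each $\partial c_i$ lies in $\partial\core(M)$ and has boundedly many triangles that are not small, and $\partial c_m$ has none.

Let $c_i'$ be the geodesic straightening of $c_i$, and let $A_i\subset M'$ be the set where $c_i'$ has degree $1$ mod $2$. For $b$ large, the straightening homotopy of a small triangle misses $M'$. Thus $A_m=M'$, and the frontier of $A_i$ in $M'$ lies in boundedly many geodesic triangles, each of area at most $\pi$. Up to measure zero, $A_i\triangle A_{i+1}$ lies in boundedly many geodesic tetrahedra, each of volume less than $2$.
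\end{proof}

A \emph{sweep} of a finite tree is a sequence of black and white colorings of its vertices, from all white to all black, changing at most one vertex at a time. An edge is \emph{mixed} if its ends have different colors. The \emph{width} of the tree is the least $k$ such that some sweep never has more than $k$ mixed edges. Passing to a subtree does not increase the width.

\begin{lm}\label{lm: tree}
A rooted tree of depth at most $\rho$, degree at most $\Delta$ and width at most $k$ has at most $(4\Delta(\rho+1))^k$ vertices.
\end{lm}
\begin{proof}
A tree of width $0$ is a point, so let $k\geq1$. For a vertex $v$, let $\cT_v$ be the subtree formed by $v$ and its descendants. Following \cite{Par}, we claim that there cannot be three disjoint such subtrees of width $k$.

Suppose there are, and take a sweep of the whole tree with at most $k$ mixed edges. Call a time special if one of the three subtrees has $k$ mixed edges. At such a time the other two, together with the path between them, have a single color, which we call the color of the time. Count the first and last times as special too, with colors white and black. Some white special time is followed, among special times, by a black one. One of the three subtrees is entirely white at the former and entirely black at the latter. In between it is swept with fewer than $k$ mixed edges, a contradiction.

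So the vertices $v$ for which $\cT_v$ has width $k$ lie on two descending paths from the root. Removing these paths deletes at most $2(\rho+1)$ vertices, and leaves at most $2\Delta(\rho+1)$ trees of width less than $k$. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: growth}]
We may assume $x$ is $\delta$-thick. Put $\eta=\delta/10$. Take a maximal $\eta$-separated subset of the $\delta$-thick part containing $x$, and join two of its points if they are within $3\eta$. This graph has bounded degree, and the balls $B(v,4\eta)$ about its vertices are embedded and have bounded overlap. Let $\cT$ be a breadth-first spanning tree of the combinatorial ball of radius $\lceil r/\eta\rceil$ about $x$. The points to be counted lie within $\eta$ of distinct vertices of $\cT$. By Lemma~\ref{lm: tree}, it suffices to bound the width of $\cT$ in terms of $N$ and $\delta$.

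If $d\geq b+1$, the balls $B(v,4\eta)$, $v\in\cT$, lie in $M'$. At step $i$, color $v$ black if $A_i$ has density more than $1/2$ in $B(v,\eta)$. Suppose $v$ is an end of a mixed edge, or the density lies in $[1/4,3/4]$. Then $B(v,4\eta)$ contains a definite volume of both $A_i$ and its complement. By the relative isoperimetric inequality, it contains a definite amount of the perimeter of $A_i$. So there are boundedly many such vertices at each step.

If $v$ changes color between steps $i$ and $i+1$, then either one of the two densities lies in $[1/4,3/4]$, or $A_i\triangle A_{i+1}$ fills half of $B(v,\eta)$. Hence boundedly many vertices change. Changing them one at a time gives a sweep with boundedly many mixed edges.
\end{proof}

\section{Unipotent dynamics}\label{sec: dynamics}
In this section, we put the dynamical argument of \cite{MMO1,MMO2} in a form that applies both to a frame bundle and to a space of geometric limits.

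We work in the upper half space, with base point $o=(0,1)$. Let $H=\psl(2,\RR)$ and $\Rh=\RR\cup\{\infty\}$. The one-parameter groups $A$, $U$, $V$ consist of the maps
$$a_s(\zeta)=e^s\zeta,\qquad u_t(\zeta)=\zeta+t,\qquad v_s(\zeta)=\zeta+is,$$
and $V_\pm=\{v_s:\pm s\geq0\}$. We give $G$ a left invariant metric.

Let $G$ act continuously on the right of a metrizable space $\cY$. Suppose each $y\in\cY$ comes with a torsion-free Kleinian group $\Gamma_y$ that fixes $y$, with $\Gamma_{yg}=g^{-1}\Gamma_yg$. Let $\inj(y)$ be the injectivity radius of $M_y=\Gamma_y\backslash\HH^3$ at $o$, and suppose it is bounded below on compact subsets of $\cY$. The basic example is $\cY=\Gamma\backslash G$, with $\Gamma_y=g^{-1}\Gamma g$ for $y=\Gamma g$.

Fix a closed $H$-invariant set $\cZ\subset\cY$. We say $\cZ$ \emph{contains a pencil at $z$} if it contains $zV_+$ or $zV_-$.

\paragraph{Recurrent sets.}
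A set $T\subset\RR$ is \emph{$k$-thick} if it contains $0$ and meets $\{r\leq|t|\leq kr\}$ for all $r>0$. A nonempty compact $A$-invariant set $Z\subset\cZ$ is \emph{recurrent} if, for some $k$, the set
$$T(y)=\{t:yu_t\in Z\}$$
is $k$-thick for every $y\in Z$. Let $\Pi_1$ and $\Pi_2$ be the half planes $\hull[0,\frac15]$ and $\hull[\frac35,\frac45]$.

\begin{lm}\label{lm: recurrent}
Let $W\subset\cZ$ be compact and nonempty, and let $O\subset W$ be open in $\cZ$. Suppose that for every $w\in W$ and $i=1,2$ there is $b_i\in AU$ with $b_io\in\Pi_i$ and $wb_i\in O$. Then $WAU$ contains a recurrent set.
\end{lm}
\begin{proof}
By compactness the $b_i$ can be drawn from a finite set, so their derivatives lie in $[\lambda,\frac1{10}]$ for some $\lambda>0$. Note that $b_1[0,1]\subset[0,\frac3{10}]$ and $b_2[0,1]\subset[\frac6{10},\frac9{10}]$. Starting from one $w\in W$ and iterating, we get a binary tree of nested intervals $J=b[0,1]$ with $b\in AU$ and $wb\in W$. Let $E$ be the Cantor set they define.

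Given $t\in E$ and $0<h\leq1$, one of these intervals contains $t$ and satisfies $\lambda|J|\leq h\leq|J|$. Hence $wu_ta_{\log h}$ lies in the compact set
$$W'=W\cdot\{u_\tau a_\sigma:0\le\tau\le1,\ \log\lambda\leq\sigma\leq0\},$$
and $E$ has a point whose distance from $t$ is between $3h/10$ and $h/\lambda$.

Put $k=4/\lambda$. Let $Z$ be the set of $y$ for which there is a closed set $F\subset\RR$ containing $0$, such that $F-t$ is $k$-thick and $yu_tA\subset W'$ for all $t\in F$. Then $Z$ is compact and $A$-invariant, and $T(y)\supset F$. It contains every limit point of $wu_ta_{\log h}$ as $h\to0$, for $t\in E$; take for $F$ a limit of the sets $(E-t)/h$.
\end{proof}

\paragraph{Polynomial divergence.}
The next lemma is the unipotent blowup of \cite[\S8]{MMO1}. We recall its proof.

\begin{lm}\label{lm: blowup}
Let $T_n$ be $k$-thick sets and let $g_n\to e$ in $G$. The following hold along a subsequence.
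\begin{enumerate}[label=\normalfont(\alph*),topsep=3pt,itemsep=0pt]
\item If $g_n\notin VH$, there are $t_n\in T_n$ and $h_n\in H$ with $u_{-t_n}g_nh_n\to v\in V-\{e\}$.
\item If $g_n\notin AUV$, there are $t_n\in T_n$ and $t_n'\in\RR$ with $u_{-t_n}g_nu_{t_n'}\to l\in AV-\{e\}$. We can take $l$ as close to $e$ as we like.
\end{enumerate}
\end{lm}
\begin{proof}
By interpolation at three points, there is $\kappa=\kappa(k)>0$ such that every polynomial $p$ of degree at most $2$ satisfies $|p(t)|\geq\kappa\max_{[-r,r]}|p|$ for some $t\in T_n\cap[-r,r]$.

(a) The circle $g_n\Rh$ has an equation $\im\zeta=\alpha_n|\zeta|^2+\beta_n\re\zeta+\gamma_n$, where $q_n(t)=\alpha_nt^2+\beta_nt+\gamma_n$ is nonconstant and tends to $0$. Choose $r_n\to\infty$ with $\max_{[-r_n,r_n]}|q_n|=1$, and $t_n\in T_n\cap[-r_n,r_n]$ with $|q_n(t_n)|\geq\kappa$. The derivatives of $q_n$ at $t_n$ tend to $0$. So the oriented circles $u_{-t_n}g_n\Rh$ accumulate on $v_s\Rh$ for some $s\neq0$.

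(b) Write $g_n^{-1}(\zeta)=(a\zeta+b)/(c\zeta+d)$ with $ad-bc=1$, and consider
$$p_n(t)=(ct+d)^2-1,\qquad q_n(t)=\im\big((at+b)\overline{(ct+d)}\big).$$
These polynomials tend to $0$ and are not both constant. Given a small $\eta>0$, choose $r_n\to\infty$ so that $\max(|p_n|,|q_n|)$ has maximum $\eta$ on $[-r_n,r_n]$, and choose $t_n\in T_n\cap[-r_n,r_n]$ where it is at least $\kappa\eta$. Put $t'_n=\re g_n^{-1}(t_n)$. The map $u_{-t_n'}g_n^{-1}u_{t_n}$ has lower left entry $c\to0$. Its value at $0$ is $iq_n(t_n)/|1+p_n(t_n)|$, and its derivative there is $1/(1+p_n(t_n))$. So it accumulates on a nontrivial map $\zeta\mapsto\lambda\zeta+is$ within $O(\eta)$ of $e$. Since $q_n'(t_n)\to0$, the number $\lambda$ is real. Now take inverses.
\end{proof}

\begin{lm}\label{lm: transverse}
Let $Z$ be recurrent, and let $Q\subset\cZ$ be a closed $AU$-invariant set with $\overline{zU}=Q$ for all $z\in Q\cap Z$. Suppose $y_n\in Q\cap Z$ and $y_ng_n\in\cZ$, where $g_n\to e$ in $G-H$. Then $\cZ$ contains a pencil at every point of $Q$.
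\end{lm}
\begin{proof}
We have $zv\in\cZ$ for some $z\in Q\cap Z$ and $v\in V-\{e\}$. This is immediate if some $g_n$ lies in $VH$. Otherwise apply Lemma~\ref{lm: blowup}(a) with $T_n=T(y_n)$, and let $z$ be a limit point of $y_nu_{t_n}$. As $v$ commutes with $U$, we get $Qv\subset\cZ$. Hence $Qava^{-1}\subset\cZ$ for all $a\in A$.
\end{proof}

\begin{prop}\label{prop: isolation}
Suppose $y\in\cZ$, the group $\Gamma_y\cap H$ is nonelementary, and $yg_n\in\cZ$ for some sequence $g_n\to e$ in $G-H$. Then $\cZ$ contains a pencil at a point of $yH$.
\end{prop}
\begin{proof}
Choose a nonelementary convex cocompact subgroup $\Delta\subset\Gamma_y\cap H$, with limit set $\Lambda_\Delta$. As $\Lambda_\Delta$ is uniformly perfect, the set
$$Z=\{yh:h\in H,\ h(0),h(\infty)\in\Lambda_\Delta\}$$
is recurrent. Let $Q$ be the closure of $\{yh:h\in H,\ h(\infty)\in\Lambda_\Delta\}$. The group $U$ acts minimally on $\Delta\backslash\{h\in H:h(\infty)\in\Lambda_\Delta\}$ \cite{Dal}, so $\overline{zU}=Q$ for all $z\in Z$. Apply Lemma~\ref{lm: transverse} to a point $yh\in Z$ and the sequence $h^{-1}g_nh$.
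\end{proof}

We say a recurrent set $Z$ has \emph{slow growth} if for each $y\in Z$, the image in $M_y$ of $\{u_to:t\in T(y),\ |t|\leq e^r\}$ can be covered by $e^{o(r)}$ unit balls as $r\to\infty$.

\begin{prop}\label{prop: alternative}
Let $Z$ be a recurrent set of slow growth. Then either $\Gamma_y\cap H$ is nonelementary for some $y\in Z$, or $\cZ$ contains a pencil at a point of $Z$.
\end{prop}
\begin{proof}
By Zorn's lemma, there is a set $Q$ that is minimal among the closed $U$-invariant subsets of $\cZ$ meeting $Z$. Then $\overline{zU}=Q$ for all $z\in Q\cap Z$. Fix $y\in Q\cap Z$, and assume $\Delta=\Gamma_y\cap H$ is elementary, hence trivial or cyclic. We claim there are
\begin{equation}\label{eq: returns}
y_n\in Q\cap Z\quad\text{and}\quad g_n\to e\text{ in }G-H\quad\text{with}\quad y_ng_n\in Q.
\end{equation}

Since $\inj$ is bounded below on $yA$, no parabolic element of $\Delta$ fixes $\infty$. It follows that only finitely many elements of $\Delta$ move the horocycle $Uo$ to within distance $1$ of itself. Indeed, either a generator is hyperbolic and fixes $\infty$, or the lower left entries of its powers tend to infinity.

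The set $T(y)-t=T(yu_t)$ is $k$-thick for each $t\in T(y)$. By induction on $j$, there are $2^j$ points of $T(y)$, pairwise at least $1$ apart, within $(3k+1)^j$ of any given one. Compare this with slow growth. For any $\eta>0$ and any $m$, we find $1$-separated times $t_0,\dots,t_m\in T(y)$ with
$$u_{t_i}=\gamma_iu_{t_0}g_i,\qquad\gamma_i\in\Gamma_y,\quad d(g_i,e)<\eta.$$
For small $\eta$ the $\gamma_i$ are distinct. If $g_i\in H$, then $\gamma_i$ is one of the finitely many elements above. So for large $m$ some $g_i$ is not in $H$. As $yu_{t_0}g_i=yu_{t_i}\in Q$, this proves \eqref{eq: returns}.

Consider the closed semigroup $L=\{l\in AV:Ql\subset Q\}$. Since $AV$ normalizes $U$, we have $l\in L$ as soon as $zl\in Q$ for one $z\in Q\cap Z$. Thus $L$ contains nontrivial elements arbitrarily close to $e$. This follows directly from \eqref{eq: returns} if $g_n\in AUV$ infinitely often, and from Lemma~\ref{lm: blowup}(b) otherwise. Hence $L$ contains a nontrivial one-parameter semigroup $L_+$.

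If $L_+\not\subset A$, then $yv_s\in\cZ$ for all $s$ in an interval with endpoint $0$. Since $ya_{-r}v_s=yv_{e^{-r}s}a_{-r}$, the set $\cZ$ contains a pencil at any limit point of $ya_{-r}$ as $r\to\infty$.

If $L_+\subset A$, then for $a\in L_+$ the set $Qa\subset Q$ is closed, $U$-invariant and meets $Z$. So $Qa=Q$, and $Q$ is $A$-invariant. Now Lemma~\ref{lm: transverse} applies to \eqref{eq: returns}.
\end{proof}

\section{Half planes in a deep core}\label{sec: half}
In this section, we prove the result that takes the place of acylindricality. A \emph{half plane} is the convex hull of a closed circular arc in $S^2$. Note that
\begin{equation}\label{eq: thick}
\text{every half plane contains an $\epsilon$-thick point,}
\end{equation}
because a component of the thin part, lifted to $\HH^3$, is a horoball or a tube about a geodesic.

\begin{thm}\label{thm: half}
There is a constant $R_0=R_0(N,\epsilon)$ with the following property. Let $\Gamma\backslash\HH^3$ be a convex cocompact structure on $N$, and let $x\in\HH^3$ be an $\epsilon$-thick point with $B(x,R_0)\subset\hull(\Lambda)$. Then a half plane containing a disk of radius $R_0$ about $x$ meets every nonempty, open, connected, $\Gamma$-invariant subset of $\HH^3$.
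\end{thm}

\paragraph{A space of limits.}
Consider the locally compact space of closed arcs on oriented circles, with angular length in $(0,2\pi]$. An arc of length $2\pi$ is a circle with a \emph{marked point}; we call it \emph{full}.

A \emph{configuration} is a pair $y=(\Gamma_y,\cI_y)$, where $\Gamma_y$ is a torsion-free Kleinian group and $\cI_y$ is a closed $\Gamma_y$-invariant set of arcs. We give both entries the Chabauty topology, and put $yg=(g^{-1}\Gamma_yg,g^{-1}\cI_y)$. The function $\inj$ is continuous, and the sets $\{\inj\geq\delta\}$ are compact.

Call $y$ \emph{$R$-admissible} if $M_y$ is a convex cocompact structure on $N$, the convex hull of its limit set contains $B(o,R)$, and some nonempty open connected $\Gamma_y$-invariant set $\Omega\subset\HH^3$ misses $\hull(I)$ for all $I\in\cI_y$. Let $\cY$ be the set of configurations that are limits of $R_n$-admissible ones, with $R_n\to\infty$. It is closed and $G$-invariant. Let $\cC(y)$ be the set of circles that underlie full arcs of $\cI_y$, and put
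$$\cZ=\{y\in\cY:\Rh\in\cC(y)\}.$$
This is a closed $H$-invariant set, and we are in the setting of Section~\ref{sec: dynamics}. We will show that $\cZ$ is empty.

In the next three lemmas, $y\in\cY$ is the limit of $R_n$-admissible configurations $(\Gamma_n,\cI_n)$, with limit sets $\Lambda_n$ and avoided sets $\Omega_n$. Note that $\Lambda_n\to S^2$ in the Hausdorff topology, and that $\Omega_n$ accumulates on every point of $\Lambda_n$.

\begin{lm}\label{lm: limit growth}
The limit set of $\Gamma_y$ is $S^2$, and every recurrent subset of $\cZ$ has slow growth.
\end{lm}
\begin{proof}
Compact parts of $M_y$ embed almost isometrically in $\Gamma_n\backslash\HH^3$ for large $n$. So by Proposition~\ref{prop: growth}, for each $\delta$ the points of $M_y$ reached from $o$ by $\delta$-thick paths of length at most $r$ are covered by polynomially many unit balls. In particular no half space embeds in $M_y$, so the limit set is $S^2$.

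Now let $Z$ be recurrent, $y\in Z$, and $t\in T(y)$ with $|t|\leq e^r$. Join $o$ to $u_to$ by the Euclidean segments through $(0,e^r)$ and $(t,e^r)$. This path has length at most $2r+1$. Each of its points has the form $go$ with $yg$ in the compact set $Z\cdot\{u_\tau:|\tau|\leq1\}$. So the path is $\delta$-thick, with $\delta$ depending only on $Z$.
\end{proof}

\begin{lm}\label{lm: no pencil}
The set $\cZ$ does not contain a pencil at $y$.
\end{lm}
\begin{proof}
Suppose it does. Then $\cC(y)$ contains a family $\mathcal F_1$ consisting of all circles in a closed round disk $D_1$ that are tangent to $\partial D_1$ at one \emph{base point}. Since the limit set is $S^2$, the group $\Gamma_y$ can move $D_1$ into any open set.

Take a translate $(D_2,\mathcal F_2)$ in the interior of $D_1$. The two families have no circle in common, so they are transverse at some interior point of $D_2$. Near this point take a third translate $(D_3,\mathcal F_3)$, so small that circles of $\mathcal F_1$ and $\mathcal F_2$ that meet in $D_3$ have their second intersection point outside $D_3$. We can then choose $C_i\in\mathcal F_i$ so that $C_3$ separates the two points of $C_1\cap C_2$. This says that the three planes $\hull(C_i)$ meet transversally in a point, and it is an open condition.

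From each $\mathcal F_i$ pick seven circles close to $C_i$, none passing through the base point of another family. On each, fix a marked point that makes it a full arc of $\cI_y$. A marked point lies on at most one chosen circle of each other family. As $6\cdot7^2<7^3$, there is a triple, again denoted $C_1,C_2,C_3$, in which each marked point lies on just one of the three circles. The circles cut $S^2$ into eight triangles, and each marked point touches two of them. So some closed triangle contains no marked point.

Approximate the three full arcs by arcs $I_{1,n},I_{2,n},I_{3,n}\in\cI_n$. For large $n$ their circles bound a nearby triangle, whose sides lie in these arcs. Their planes meet in a point $x_n$, which lies in all three sets $\hull(I_{i,n})$. By convexity, the cone from $x_n$ over the boundary of the triangle lies in the union of these sets, so it misses $\Omega_n$. But the cone separates $\HH^3$, and $\Lambda_n$ has points inside and outside the triangle. This contradicts the connectedness of $\Omega_n$.
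\end{proof}

\begin{lm}\label{lm: elementary}
If $y\in\cZ$, then $\Gamma_y\cap H$ is elementary.
\end{lm}
\begin{proof}
Suppose not. By Proposition~\ref{prop: isolation} and Lemma~\ref{lm: no pencil}, the circle $\Rh$ is isolated in $\cC(y)$. Choose arcs $I_n\in\cI_n$, on circles $C_n$, that converge to $\Rh$ with a marked point $\xi$.

Since $\Gamma_y\cap H$ is nonelementary, it contains hyperbolic elements $f_1,f_2$, not fixing $\xi$, that map some closed round disk $D\not\ni\xi$ to disjoint subsets of its interior. The interior of $D$ meets $\Rh$. Choose $f_{i,n}\in\Gamma_n$ converging to $f_i$. For large $n$ they act on $D$ in the same way. Let $\mathcal S_n$ be the monoid generated by $f_{1,n}$ and $f_{2,n}$.

For $\gamma\in\mathcal S_n$, the map $\gamma^{-1}$ sends the disk $S^2-D$ into itself. The gaps $C_n-I_n$ shrink to the point $\xi$ of this disk. By the Schwarz lemma,
\begin{equation}\label{eq: gaps}
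\sup_{\gamma\in\mathcal S_n}\operatorname{diam}\gamma^{-1}(C_n-I_n)\to0.
\end{equation}

Let $\cU$ be a compact neighborhood of $\Rh$ in the space of circles. Take it so small that all its members meet $D$, and that $\Rh$ is the only member of $\cC(y)$ in $f_1^{-1}\cU\cup f_2^{-1}\cU$. We claim that for large $n$, we have $\gamma^{-1}C_n\in\cU$ for all $\gamma\in\mathcal S_n$. Otherwise, for infinitely many $n$ let $\gamma_n$ be a shortest word for which this fails. The circles $\gamma_n^{-1}C_n$ accumulate on a circle $C'\neq\Rh$ in $f_1^{-1}\cU\cup f_2^{-1}\cU$. By \eqref{eq: gaps}, the arcs $\gamma_n^{-1}I_n\in\cI_n$ accumulate on a full arc of $C'$. So $C'\in\cC(y)$, a contradiction.

Thus for large $n$, the circle $C_n$ meets $\gamma D$ for every $\gamma\in\mathcal S_n$. It therefore contains the Cantor set defined by these nested disks. As $f_{1,n}$ maps this Cantor set into itself, it preserves $C_n$. Since $f_1\xi\neq\xi$, the gaps of $I_n$ and $f_{1,n}I_n$ are disjoint, and so
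$$\hull(C_n)=\hull(I_n)\cup\hull(f_{1,n}I_n).$$
This whole plane misses $\Omega_n$. But $C_n$ separates $\Lambda_n$, which again contradicts connectedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: half}]
Suppose there is a counterexample with $R_0=n$ for every $n$. Normalize it so that $x=o$ and the half plane is the hull of an arc $I_n\subset\Rh$. Then $(\Gamma_n,\overline{\Gamma_nI_n})$ is $n$-admissible and has $\inj\geq\epsilon$, and the angular length of $I_n$ tends to $2\pi$. A subsequence converges to a point of $\cZ$, so $\cZ$ contains a point with $\inj\ge\epsilon$.

By \eqref{eq: thick}, Lemma~\ref{lm: recurrent} applies to $W=\cZ\cap\{\inj\geq\epsilon/2\}$ and $O=\cZ\cap\{\inj>\epsilon/2\}$. It yields a recurrent set, which has slow growth by Lemma~\ref{lm: limit growth}. Both alternatives of Proposition~\ref{prop: alternative} are excluded by Lemmas~\ref{lm: no pencil} and \ref{lm: elementary}.
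\end{proof}

\section{Rigidity}\label{sec: proofs}
In this section, we prove Theorem~\ref{thm: main}, and then check its hypothesis in the situations of Theorems~\ref{thm: qf} and \ref{thm: all}.

For a convex cocompact $M$ with $M^*\neq\emptyset$, let $F^*=\{\Gamma g:g\Rh\in\cC^*\}\subset\Gamma\backslash G$. The $H$-invariant subsets of $F^*$ correspond to the $\Gamma$-invariant subsets of $\cC^*$. We use two known facts about such an $M$, neither of which involves its topology.
\begin{enumerate}[label=(F\arabic*),topsep=3pt,itemsep=0pt]
\item If a family of circles covers a nonempty open subset of $\Lambda$, then one of them has an orbit that is dense in the space of circles meeting $\Lambda$ \cite[\S4]{MMO1}.
\item $P^*$ is closed in $M^*$ if and only if $\Gamma C$ is closed in $\cC^*$ \cite[\S2]{MMO2}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Put $R=2R_0+5$, and let $K$ be as in the definition of $R$-deep. Let $\Omega\subset\HH^3$ be the preimage of the open unit neighborhood of $K$. It is connected, since $\pi_1(K)\to\pi_1(M)$ is onto. In particular it meets $\hull(C)$ for every $C\in\cC^*$.

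We claim that if $go\in\overline\Omega$, then $g\Pi_1$ and $g\Pi_2$ both meet $\Omega$. The half plane $g\Pi_i$ passes within distance $3$ of $go$. So it contains a smaller half plane $\Pi'$ that stays at distance at least $R_0$ from the boundary of $g\Pi_i$, and has a point within $R_0+3$ of $go$. By \eqref{eq: thick}, we can continue from that point inside $\Pi'$ until we first reach an $\epsilon$-thick point $x$. The image of $x$ is joined to $K$ by a path of electric length at most $R_0+4$. Hence $B(x,R_0)\subset\hull(\Lambda)$, and the claim follows from Theorem~\ref{thm: half}.

Now let $E\subset F^*$ be $H$-invariant and not dense in $F^*$, and let $\overline E$ be its closure in $\cY=\Gamma\backslash G$. Then $\overline E$ contains no pencil at a point of $F^*$. Indeed, the circles of such a pencil would cover an open disk meeting $\Lambda$, and (F1) would make $E$ dense.

Let $z\in\overline E\cap F^*$. Let $W$ and $O$ be the sets of frames $\Gamma g\in\overline{zH}$ with $go\in\overline\Omega$ and with $go\in\Omega$ respectively. Then $W$ is a nonempty compact subset of $F^*$. By the claim and Lemma~\ref{lm: recurrent}, there is a recurrent set $Z\subset\overline{zH}\cap F^*$. It has slow growth because its projection to $M$ is compact. By Proposition~\ref{prop: alternative}, some $y\in Z$ has $\Gamma_y\cap H$ nonelementary. By Proposition~\ref{prop: isolation}, applied with $\cZ=\overline E$, the orbit $yH$ is open in $\overline E$. It therefore meets both $zH$ and $E$, so
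$$zH=yH\subset E.$$
Thus $E$ is closed in $F^*$, and all its orbits have nonelementary stabilizers.

This proves (ii). For (i), let $E$ be a single orbit. If it is not dense, use (F2). If it is dense, then $P$ is dense in $M$, since every point of $M$ lies on a plane meeting $M^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: qf}]
We use the comparison between electric distance and distance in the curve complex, due to Bowditch \cite[Thm.~5.4]{Bow1}; see also \cite[Thm.~4.1]{BS}, \cite{BB} and \cite{APT}. For $\epsilon$ small in terms of $g$, and for any $\ell$, there is a constant $c=c(g,\epsilon,\ell)$ such that
$$d_S(\alpha,\beta)\leq c\,d_\epsilon(\alpha,\beta)+c$$
whenever $\alpha$ and $\beta$ are loops of length at most $\ell$ in $Q(X,Y)$ representing essential simple curves on $S$. (Such loops lie at bounded electric distance from their geodesic representatives.)

The boundary components $\Sigma_+,\Sigma_-$ of the convex core are incompressible hyperbolic surfaces, so they have bounded electric diameter. By Sullivan's theorem \cite{EM} they are uniformly bilipschitz to $X$ and $Y$, so they carry bounded loops representing the shortest geodesics of $X$ and $Y$. Hence if $d_S(X,Y)$ is large in terms of $g$, then $d_\epsilon(\Sigma_+,\Sigma_-)\geq2R+4$, with $R$ as in Theorem~\ref{thm: main}.

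Approximate $d_\epsilon(\cdot,\Sigma_+)$ on the core to within $1/2$ by a smooth function, and take a regular value in $(R+1,R+2)$. The level set is a closed surface homologous to $S$, at electric distance at least $R$ from $\Sigma_+\cup\Sigma_-$. Each of its components separates $S\times[0,1]$, and so is homologous to $0$ or $\pm S$. Thus some component $K$ maps to $S$ with degree $\pm1$, and $\pi_1(K)\to\pi_1(S)$ is onto. So $Q(X,Y)$ is $R$-deep.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: all}]
A limit $M_\infty$ as in the statement exists by Ohshika's realization theorem \cite[Thm.~1.2]{Ohs}, applied with empty parabolic locus and an ending lamination on every component of $\partial N$. It suffices to show that if convex cocompact structures $M_n$ on $N$ converge algebraically to such an $M_\infty$, then $M_n$ is $R$-deep for large $n$. Since $M_\infty$ is tame with limit set $S^2$, the convergence is also geometric \cite[\S9]{Can}.

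Let $K$ be a compact core of $M_\infty$, and put $\epsilon'=3\epsilon/2$. As there are no cusps, the $\epsilon'$-thin part of $M_\infty$ consists of bounded tubes that are a definite distance apart. So the set $\{d_{\epsilon'}(\cdot,K)\leq2R\}$ lies in the interior of a compact submanifold $K'$.

For large $n$ there are almost isometric embeddings $\phi_n:K'\to M_n$, sending $\epsilon'$-thick points to $\epsilon$-thick points. By algebraic convergence $\phi_n(K)$ carries $\pi_1(M_n)$. Since the limit sets converge to $S^2$, we have $\phi_n(K')\subset M_n^*$. A path from $\phi_n(K)$ to $\partial\core(M_n)$ must leave $\phi_n(K')$, so its electric length is at least $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: generic}]
By (i), a plane that meets $M^*$ and is not dense gives a nontrivial element of $\Gamma$ whose squared trace is real. On quasifuchsian space and on Schottky space, the squared trace of each nontrivial element is a nonconstant holomorphic function. It is therefore real only on a set of measure zero.
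\end{proof}

\section{Quasifuchsian examples}\label{sec: examples}
In this section, we prove Theorem~\ref{thm: wild} using groups generated by reflections in a closed chain of circles.

Put $\rho=1/\sqrt3$. Take a closed polygon in $\mathbb C$ with sides of length $1$, whose nonadjacent vertices are more than $2\rho$ apart, and draw the disk of radius $\rho$ about each vertex. Adjacent circles meet at exterior angle $\pi/3$, and the other pairs of disks are disjoint. The reflections in these circles generate a discrete group $\widehat\Gamma$, whose limit set $\Lambda$ is a Jordan curve inside the union of the open disks. Let $\Gamma\subset\widehat\Gamma\cap G$ be torsion-free of finite index. Then $M=\Gamma\backslash\HH^3$ is quasifuchsian and convex cocompact.

A \emph{column} is a triple of consecutive vertices $z-i,z,z+i$ such that all other vertices are at distance at least $2$ from $z$. Its three reflections generate a nonelementary group $\Delta$, whose limit set $\Lambda_\Delta$ is a Cantor set in the vertical line $\ell$ through $z$.

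\begin{lm}\label{lm: column}
A circle orthogonal to $\ell$ at two points of $\Lambda_\Delta$ meets $\Lambda$ only in these points. The horizontal line through $p\in\Lambda_\Delta$ meets $\Lambda$ only in $p$ and in disks not belonging to the column.
\end{lm}
\begin{proof}
Assume $z=0$. A reflection moves a point outside its disk toward the center. By induction on word length, $\gamma(\infty)\in[-i,i]$ for all $\gamma\neq e$ in $\Delta$. Hence $\Lambda_\Delta\subset[-i,i]$.

The disks not in the column lie in $D=\{|\zeta|\geq2-\rho\}\cup\{\infty\}$, which misses $[-i,i]$. A point of $\Lambda-\Lambda_\Delta$ can be moved by $\Delta$ out of the three open disks of the column, and then it lies in one of the other disks. So $\Lambda$ is covered by $\Lambda_\Delta$, the other disks, and the sets $\gamma D$ with $\gamma\in\Delta-\{e\}$.

Every $\gamma D$, including $D$ itself, is a round disk orthogonal to $\ell$ that misses $\Lambda_\Delta$. This gives the first statement. For $\gamma\neq e$ the disk $\gamma D$ also misses $\infty$, which gives the second.
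\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: wild}]
For the column with $z=0$, fix a hyperbolic element of $\Delta\cap G$ whose fixed points separate $\Lambda_\Delta$ in the circle $\ell\cup\{\infty\}$. Let $i\tau$ be its repelling fixed point, so $|\tau|\le1$.

Choose a polygon with $2m$ widely spaced columns centered at points $p_j-i\tau$, $p_j\in\RR$, such that all its other disks miss $\RR$. For instance, extend the columns vertically and join their ends far above and far below $\RR$. Put $C=\Rh$. By Lemma~\ref{lm: column},
$$C\cap\Lambda=\{p_1,\dots,p_{2m}\}.$$
For the uncountable example, let one of the upper connecting arcs also descend vertically to $\RR$, far from the columns, run through three consecutive vertices on $\RR$, and rise again. The three corresponding reflections generate a nonelementary group $\Delta_0$ preserving $C$. So $C\cap\Lambda$ contains a Cantor set, while outside these three open disks it still consists of the points $p_j$.

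Let $f_j\in\Gamma$ be a power of the chosen element for the $j$th column. The circles $f_j^nC$ converge to the circle $C_j$ orthogonal to the line of the column at the two fixed points of $f_j$. The circle $C_j$ separates $\Lambda$, and hence so does $C$. By Lemma~\ref{lm: column} we have $|C_j\cap\Lambda|=2$, so $C_j\notin\Gamma C$. By (F2), $P^*$ is not closed in $M^*$.

To see that $P^*$ is not dense, choose coordinates in which $p_j=0$, the map $f_j$ is a dilation, and $C_j=\Rh$. Since $\Lambda$ is $f_j$-invariant and meets $C_j$ only at $0$ and $\infty$, it avoids a double cone about the real axis. The circle $C$ is tangent to $C_j$ at $0$. So for $\zeta\in C$ near $0$, we have $|\im\zeta|=O(|\zeta|^2)$ and $\operatorname{dist}(\zeta,\Lambda)\geq c|\zeta|$ with $c>0$. A point $(\zeta,h)\in\hull(C)\cap\hull(\Lambda)$ near $0$ therefore has $h\geq c|\zeta|$. As it tends to $p_j$, it stays at bounded distance from the axis of $f_j$, and its distance to $\hull(C_j)$ tends to zero.

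The set $\hull(C)\cap\hull(\Lambda)$ accumulates at infinity only on the $p_j$. In the second example, this holds after restricting to a fundamental domain of $\Delta_0$. Hence the closure of its image in $\widehat\Gamma\backslash\HH^3$ lies in the images of $\hull(C)$ and the $\hull(C_j)$. So the closure of $P^*$ lies in finitely many planes of $M$, and has measure zero.
\end{proof}

\end{document}
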